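# Nonlinear instability of the product of Minkowski space and Eguchi-Hanson space

Claude

*Autonomous unpublished manuscript*

**Abstract.** The product of $\mathbb R^{1,1}$ with Eguchi-Hanson space is a static, geodesically complete, linearly stable solution of the vacuum Einstein equations. We prove that it is nonlinearly unstable in every Sobolev norm. There are smooth initial data, arbitrarily close to the static data in $H^m$, whose evolution contracts a two-sphere to a point in finite time. The curvature blows up faster than any power, and the singularity is visible from infinity. The proof splits metric perturbations into a fibrewise harmonic part and a remainder.

## 1 Introduction

The product of Minkowski space with a Ricci-flat manifold carrying a parallel spinor solves the vacuum equations and has no exponentially growing linear modes. Penrose [Pe] argued that small perturbations of such products should nevertheless produce singularities. Andersson, Blue, Wyatt and Yau [ABWY] proved the opposite for a compact internal manifold and at least nine Minkowski space dimensions, for data that are small in a Sobolev norm and Schwarzschild near infinity. This leaves a question: can arbitrarily small smooth perturbations of a linearly stable vacuum end in a curvature singularity, and can that singularity be naked?

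Naked singularities were constructed for scalar fields in [Ch], for fluids in [GHJ], and in vacuum, from data of limited regularity, in [RS, SR]. Vacuum examples in $5+1$ dimensions were obtained by a combination of analysis and numerics in [AZ]. All of these are built around self-similar solutions, and none is close to a regular static solution in a smooth topology. Perturbations of a static vacuum have been seen to form naked singularities in simulations of the black string [LP], which is linearly unstable and has a horizon.

In this article we answer both parts of the question affirmatively. Let $(X,g_1)$ be Eguchi-Hanson space and let $\gamma_0=dx^2+g_1$ on $\Sigma=\mathbb R\times X$. The main result is Theorem 4.8:

**Theorem.** *For all $m\in\mathbb N$ and $\delta>0$ there is a smooth, complete vacuum initial data set $(\Sigma,\gamma,K)$ with*
$$\|\gamma-\gamma_0\|_{H^m}+\|K\|_{H^m}<\delta$$
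*whose maximal future globally hyperbolic development $M$ has the following properties.*

1. *$M$ contains a timelike curve of finite length along which $R_{\alpha\beta\mu\nu}R^{\alpha\beta\mu\nu}$ tends to infinity faster than every negative power of the remaining proper time.*
2. *$M$ contains the flat region $\mathcal F=\{|x|<T<\sqrt{x^2+|y|^2}\}$ of $\mathbb R^{1,1}_{T,x}\times\mathbb R^4_y/\{\pm1\}$. The cone $T=\sqrt{x^2+|y|^2}$, $y\ne0$, is part of a Cauchy horizon, and future null infinity is incomplete.*
3. *Every point of the curve lies in the causal past of a complete outgoing null ray in $\mathcal F$.*

Incompleteness is meant in the affine-length sense of [RS, Definition 1.1], applied to the part of an outgoing cone that lies in $\mathcal F$. Taking products with flat tori gives the same instability in every spacetime dimension at least six. The data are special, so the theorem does not contradict cosmic censorship for generic data. As $X$ is non-compact, it also has no bearing on the conjecture in [ABWY] that compactifications over $\mathbb R^{1,3}$ are stable.

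The mechanism is that the area $\zeta(t,x)$ of the minimal sphere in $X$ approximately solves the linear wave equation on $\mathbb R^{1,1}$. Two long waves of small energy can therefore drive it to zero. We arrange for it to vanish to infinite order, so that the sphere always remains much smaller than the scale on which it varies.

The main tool comes from Platt's work on resolutions of $G_2$-orbifolds [Pl], which builds on Walpuski [Wa]. A tensor is split into a part that is harmonic on each Eguchi-Hanson fibre and a remainder. The first part is controlled by an operator on the base and the second by weighted estimates on the fibre, and the two are given different weights. We use this splitting twice: to construct a solution to infinite order (Proposition 4.5), and to prove an energy estimate whose growth rate does not involve the curvature scale of the fibre (Proposition 4.6).

The Eguchi-Hanson scale was used as a dynamical parameter for Ricci flow in [BK, DO]. Null waves with varying Ricci-flat fibres appear in [AKM]. Constructing a very accurate approximate solution and then solving away from the singularity is a familiar strategy for wave equations, see [KST].

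## 2 Background

### 2.1 The Eguchi-Hanson family

Let $X=T^*S^2$ with zero section $S$. Identify $X\setminus S$ with $(\mathbb R^4\setminus0)/\{\pm1\}$ and put $r=|y|$. Let $\alpha_1,\alpha_2,\alpha_3$ be the standard invariant orthonormal coframe on $S^3$. For $z\ge0$ define
$$g_z=\frac{r^2}{R}\,(dr^2+r^2\alpha_1^2)+R\,(\alpha_2^2+\alpha_3^2),\qquad R=R_z=\sqrt{z^2+r^4}.$$
The metric $g_0$ is flat. For $z>0$, $g_z$ extends to a complete $U(2)$-invariant hyperkähler metric on $X$, and $y\mapsto\sqrt z\,y$ pulls it back to $zg_1$. Its volume form does not depend on $z$. Below, *invariant* means $U(2)$-invariant, and $\langle\cdot,\cdot\rangle_X$ is the $L^2$ product on $X$.

**Lemma 2.1.** *The tensor $o_z=\partial_zg_z$ is trace-free and divergence-free, and $\Delta o_z+2\,\mathrm{Rm}(o_z)=0$. Moreover*
$$|o_z|^2=4z^2R^{-4},\qquad \langle o_z,o_z\rangle_X=\pi^2,\qquad \Delta(R^{-1})=-2|o_z|^2 .$$

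*Proof.* The first sentence is [BK, Proposition 2.1]. The rest is a direct calculation, using $\Delta f=r^{-3}(rRf')'$ for radial $f$. ∎

With $w=R^{1/2}$ we have $|\nabla^j(z\partial_z)^lg_z|\lesssim z^2w^{-4-j}$ for $l\geq1$, and $|\nabla^j\mathrm{Rm}|\lesssim z^2w^{-6-j}$.

### 2.2 The reduced Einstein equations

On $\mathbb R^{1,1}$ put $u=t-x$, $v=t+x$, $\eta=-du\,dv$ and $\Box=-\partial_t^2+\partial_x^2=-4\partial_u\partial_v$. Indices $a,b$ refer to this base and $i,j$ to $X$. Base derivatives are taken at a fixed point of $X$.

For a positive function $\zeta(t,x)$ let $\bar g=\eta+g_\zeta$, with Levi-Civita connection $\bar\nabla$. For $g=\bar g+h$ define
$$\mathcal E(\zeta,h)=-2\,\mathrm{Ric}(g)+\mathcal L_Vg,\qquad V^\lambda=g^{\alpha\beta}\big(\Gamma(g)-\Gamma(\bar g)\big)^\lambda_{\alpha\beta}.$$
The standard formula for this operator is
$$\mathcal E_{\mu\nu}=g^{\alpha\beta}\bar\nabla_\alpha\bar\nabla_\beta h_{\mu\nu}-2g^{\alpha\beta}\bar g^{\lambda\kappa}g_{\lambda(\mu}\bar R_{\nu)\alpha\kappa\beta}+g^{-1}*g^{-1}*\bar\nabla h*\bar\nabla h.\tag{2.1}$$
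Thus $\mathcal E=0$ is a quasilinear wave system for $h$. We use local existence, continuation and finite propagation speed for such systems, see [Ri]. If $\mathcal E=0$, the Bianchi identity gives $\Box_gV+\mathrm{Ric}(V)=0$. So if $V$ vanishes at early times, then $V\equiv0$ and $g$ is Ricci-flat.

Let $\Theta_a=\frac12\partial_ag_\zeta=\frac12(\partial_a\zeta)o_\zeta$. Let $D$ be the connection for which $\partial_t,\partial_x$ are parallel, $D_i=\nabla_i$ is the Levi-Civita connection of the fibre, and $D_a\partial_j=(\Theta_a)^i_j\partial_i$. It preserves the metric $e=dt^2+dx^2+g_\zeta$, which we use to measure tensors. Since the volume form is constant in $(t,x)$, one can integrate by parts with $D$.

A symmetric 2-tensor on spacetime restricts on each fibre to a section of
$$E=\mathrm{Sym}^2T^*X\oplus(T^*X)^{2}\oplus\mathbb R^3.$$
Let $L_z$ act as $\Delta+2\,\mathrm{Rm}$ on the first summand and as the rough Laplacian $\Delta=-\nabla^*\nabla$ on the others.

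**Lemma 2.2.** *We have $\mathcal E(\zeta,h)=-2\,\mathrm{Ric}(\bar g)+L_\zeta h+\mathcal N(\zeta,h)$, where*
$$\mathcal N=\eta^{ab}D_aD_bh+\mathcal Bh+\mathcal Ch+\mathcal Q(h),$$
$$\mathcal Bh=\Theta*\nabla h+\nabla\Theta*h,\qquad \mathcal Ch=(D_a\Theta+\Theta*\Theta)*h,$$
*and $\mathcal Q(h)=h*\bar\nabla^2h+\bar\nabla h*\bar\nabla h+\overline{\mathrm{Rm}}*h*h$, with coefficients smooth in $h$. The operator $\mathcal B$ changes the parity of the number of base indices. Furthermore,*
$$\mathrm{Ric}(\bar g)_{ab}=-\langle\Theta_a,\Theta_b\rangle,\quad \mathrm{Ric}(\bar g)_{ai}=0,\quad \mathrm{Ric}(\bar g)_{ij}=-\eta^{ab}(D_a\Theta_b)_{ij},$$
$$\pi^{-2}\langle-2\,\mathrm{Ric}(\bar g),o_\zeta\rangle_X=\Box\zeta.\tag{2.2}$$

*Proof.* We have $\bar\nabla=D+\mathcal A$ with $\mathcal A_a=0$, $\mathcal A_i\partial_a=\Theta_a\partial_i$ and $\mathcal A_i\partial_j=-\eta^{ab}(\Theta_b)_{ij}\partial_a$. The curvature components with an odd number of base indices are of the form $\nabla\Theta$. The others are the fibre curvature plus terms $D_a\Theta$ and $\Theta*\Theta$. Insert this in (2.1) and use $\operatorname{tr}\Theta_a=0$ and $\operatorname{div}\Theta_a=0$. This gives everything except (2.2).

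The fibre part of $-2\,\mathrm{Ric}(\bar g)$ is $(\Box\zeta)o_\zeta+\eta^{ab}\partial_b\zeta\,D_ao_\zeta$. The last term is orthogonal to $o_\zeta$, because $\langle o_\zeta,o_\zeta\rangle_X$ is constant. ∎

## 3 The Lichnerowicz Operator on Eguchi-Hanson Space

Write $Q_z(\psi)=-\langle L_z\psi,\psi\rangle_X$.

**Proposition 3.1.** *The following hold for invariant sections of $E$, with constants independent of $z>0$.*

1. *If $L_z\psi=0$ and $|\psi|=O(w^{-1})$, then $\psi$ is a multiple of $o_z$.*
2. *If $\psi\in H^1$ and $\psi\perp o_z$, then $\|\psi/w\|_{L^2}^2+\|\nabla\psi\|_{L^2}^2\lesssim Q_z(\psi)\lesssim\|\nabla\psi\|_{L^2}^2$.*
3. *If $f\perp o_z$ and $|\nabla^jf|\lesssim w^{-3-j}$ for all $j$, then there is a unique $k\perp o_z$ with $L_zk=f$ and $|\nabla^jk|\lesssim w^{-1-j}$. Each bound on $k$ depends linearly on finitely many bounds on $f$.*

*Proof.* By scaling, take $z=1$. On all components except the trace-free symmetric one, $L$ is the rough Laplacian. There $Q\geq0$, and the maximum principle excludes decaying solutions.

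The trace-free symmetric tensors form $\Lambda^+\otimes\Lambda^-$. In a parallel frame of $\Lambda^+$, $-L$ is the Hodge Laplacian on three copies of $\Lambda^-$, see [Bi]. Hence $Q\ge0$. The harmonic 2-forms on $X$ that decay at a rate in $(-4,0)$ form a one-dimensional space [Pl], so the decaying kernel of $L$ is three-dimensional. The group $U(2)$ fixes the harmonic form and one parallel self-dual form, and rotates the other two. This proves (1).

For (2), recall the Hardy inequality $\|\psi/w\|\lesssim\|\nabla\psi\|$, which gives the upper bound. Suppose $\psi_n\perp o$, $\|\nabla\psi_n\|=1$ and $Q(\psi_n)\to0$. Pass to a weak limit $\psi$. The curvature term in $Q$ is weakly continuous because $w^2|\mathrm{Rm}|\to0$, and the pairing with $o$ is continuous because $wo\in L^2$. So $\psi\neq0$, $\psi\perp o$ and $Q(\psi)\le0$. Then $\psi$ minimises $Q$, so $L\psi=0$. Interior estimates and $\psi/w\in L^2$ give $|\psi|=O(w^{-1})$, contradicting (1).

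For (3), the flat Laplacian on $\mathbb R^4$ has no indicial roots in $(-2,0)$. By [LM], $L:C^{2,\alpha}_{-1}\to C^{0,\alpha}_{-3}$ is therefore Fredholm, and its image is the annihilator of its kernel. Now apply (1) and Schauder estimates. ∎

## 4 Vacuum Metrics from Colliding Waves

We construct the spacetime with time reversed, so that the singularity lies in the past. Two exact waves inflate the sphere from size zero and collide in the wedge
$$W=\{u\ge0,\ v\ge0,\ t\le2\}.$$

### 4.1 The two waves

**Lemma 4.1.** *Let $z=z(u)>0$ and $h=H\,du^2$ with $H=z'^2/(4R_z)$. Then $\eta+g_z+h$ is Ricci-flat and $\mathcal E(z,h)=0$.*

*Proof.* The form $du$ is null and parallel for both $\bar g$ and $g$, and $H$ is independent of $v$. Hence $V=0$ and $\mathrm{Ric}(g)=\mathrm{Ric}(\bar g)-\frac12(\Delta H)du^2$. By Lemma 2.2, $\mathrm{Ric}(\bar g)=-\frac14z'^2|o_z|^2du^2$. The two terms cancel by Lemma 2.1. ∎

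Let $F(u)=0$ for $u\le0$, $F(u)=1$ for $u\ge2$, and
$$F(u)=\frac{e^{-1/u}}{e^{-1/u}+e^{-1/(2-u)}}\qquad(0<u<2).$$
This function is smooth and non-decreasing, and $F(u)+F(2-u)=1$. For small $\varepsilon>0$ and $\sigma\in(0,1]$ define
$$\zeta_0=\varepsilon^2\big(e^{-1/\sigma}+F(u)+F(v)\big),\qquad P=\frac{p(u)\,du^2+p(v)\,dv^2}{R_{\zeta_0}},\qquad p=\tfrac14\varepsilon^4F'^2 .$$
By Lemma 4.1, $\mathcal E(\zeta_0,P)=0$ outside $W$. The parameter $\sigma$ keeps everything smooth and will tend to zero at the end. All constants are independent of $\varepsilon$ and $\sigma$. Put
$$\rho=\zeta_0^{1/2},\quad w=R_{\zeta_0}^{1/2},\quad \varpi=\min(w,1),\quad \tau=t+\sigma,\quad \Lambda=\tau^{-2},\quad \omega=\varepsilon e^{-1/\tau}.$$
Note that $\omega'=\Lambda\omega$, and that $\rho$ is non-decreasing in $u$ and $v$. On $W$ we have
$$\omega\lesssim\rho\lesssim\varepsilon e^{-1/(4\tau)}\le\omega^{1/4},\qquad |\partial^I\zeta_0|\lesssim\Lambda^{|I|}\zeta_0,\qquad |\nabla^j\partial^IP|\lesssim\Lambda^{2+|I|}\rho^4w^{-2-j}.\tag{4.1}$$
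The first bound follows from $t\le\max(u,v)\le2t$. The other two follow from $|F^{(l)}(u)|\lesssim u^{-2l}e^{-1/u}$, by treating $u\geq\tau/2$ and $u\le\tau/2$ separately. The lower bound on $\rho$ and the bound on $\partial^I\zeta_0$ hold on the whole slab $0\le t\le2$. In particular, for all $C,\theta>0$ we have $\Lambda^C\rho^\theta\to0$ uniformly on $W$ as $\varepsilon\to0$.

### 4.2 An approximate solution

**Definition 4.2.** For a positive function $m$, write $T=\mathcal O(m)$ if
$$|\nabla^j\partial^IT|\le C_{j,I,\theta}\,\rho^{-\theta}\varpi^{-j}m\quad\text{on }W\times X$$
for all $j$, $I$ and $\theta>0$. Here the norm and $\nabla$ come from $g_{\zeta_0}$. Let $\mathcal S(m)$ be the space of such $T$ that are smooth on $\{t\le2\}\times X$, invariant, and zero outside $W\times X$. The best constants are its seminorms. We abbreviate $m_\beta=\varpi^\beta(1+r)^{-4}$.

Powers of $\Lambda$ do not affect these classes. We have $\rho\,m_{\beta-1}\le m_\beta$, $o_{\zeta_0}=\mathcal O(\rho^2m_{-4})$ and $\Theta=\mathcal O(\rho^4m_{-4})$. Integration over the fibre gives, for $\beta<0$,
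$$T=\mathcal O\big(\rho^s\varpi^\beta(1+r)^{-2}\big)\ \Longrightarrow\ \langle T,o_{\zeta_0}\rangle_X=\mathcal O(\rho^{s+2+\beta}).\tag{4.2}$$

Call $(\zeta,h)$ *admissible* if $\zeta-\zeta_0\in\mathcal S(\rho^3)$, $h-P\in\mathcal S(\rho^3m_{-1})$, $|\zeta-\zeta_0|\le\zeta_0/2$ and $|h|\le1/10$. The bounds just stated then also hold with $\zeta$ in place of $\zeta_0$. The fibrewise harmonic part of the error is
$$\Pi(\zeta,h)=\pi^{-2}\langle\mathcal E(\zeta,h),o_\zeta\rangle_X .$$

**Lemma 4.3.** *If $(\zeta,h)$ is admissible, then $\Pi(\zeta,h)=\Box\zeta+\mathcal O(\rho^3)$. Suppose that $(\zeta+\xi,h+k)$ is admissible too, where $\xi\in\mathcal S(\rho^{s-1/2})$, $k\in\mathcal S(\rho^sm_{-1})$ and $s\ge3$. Then*
$$\mathcal E(\zeta+\xi,h+k)-\mathcal E(\zeta,h)-(\Box+L_{\zeta_0})k\in\mathcal S(\rho^{s+1/2}m_{-3}),$$
$$\Pi(\zeta+\xi,h+k)-\Pi(\zeta,h)-\Box\xi\in\mathcal S(\rho^s).$$

*Proof.* Since $L_\zeta o_\zeta=0$, Lemma 2.2 gives the exact identity
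$$\Pi=\Box\zeta+\pi^{-2}\langle\mathcal N,o_\zeta\rangle_X .$$
We have $h=\mathcal O(\rho^3\varpi^{-1}(1+r)^{-2})$, and therefore $\mathcal N=\mathcal O(\rho^3\varpi^{-1}(1+r)^{-2})+\mathcal O(\rho^4m_{-3})$. By (4.2), $\langle\mathcal N,o_\zeta\rangle_X=\mathcal O(\rho^3)$.

Admissible pairs form a convex set, so it suffices to estimate first variations. Varying $\zeta$ by $\xi$ changes $\bar g$ by $\xi o_\zeta=\mathcal O(\rho^{s+3/2}m_{-4})$. It changes $\mathrm{Ric}(\bar g)$ by a term of the same size, since the formula in Lemma 2.2 contains only base derivatives. The other terms of $\mathcal E$ change by this amount times $\mathcal O(\varpi^{-2}\rho^2)$. All of this is $\mathcal O(\rho^{s+1/2}m_{-3})$. The variation of $\langle\mathcal N,o_\zeta\rangle_X$ is $\mathcal O(\rho^3)$ times the relative size $\mathcal O(\rho^{s-5/2})$ of $\xi/\zeta$, so it is $\mathcal O(\rho^{s+1/2})$.

Now vary $h$ by $k$. The term $\mathcal Bk$ is $\mathcal O(\rho^{s+1}m_{-3})$. The terms $\eta^{ab}D_aD_bk-\Box k$ and $\mathcal Ck$ and the variation of $\mathcal Q$ are $\mathcal O(\rho^{s+2}m_{-3})$. So $\mathcal N$ changes by $\Box k+\mathcal O(\rho^{s+1}m_{-3})$, and by (4.2) the pairing of this with $o_\zeta$ is $\mathcal O(\rho^s)$. Finally, $(L_\zeta-L_{\zeta_0})k=\mathcal O(\rho^{s+1}m_{-3})$. ∎

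The next proposition inverts $\Box+L_{\zeta_0}$ approximately. It requires the harmonic part of the source to be smaller, by a factor $\rho^{1/2}$, than (4.2) would give. The proof is in Section 5.1.

**Proposition 4.4.** *Let $s\ge3$ and $f\in\mathcal S(\rho^sm_{-3})$ with $\langle f,o_{\zeta_0}\rangle_X\in\mathcal S(\rho^{s-1/2})$. Then there is $k\in\mathcal S(\rho^sm_{-1})$ with*
$$(\Box+L_{\zeta_0})k-f\in\mathcal S(\rho^{s+1/2}m_{-3}).$$
*If in addition $|\nabla^j\partial^If|\lesssim\Lambda^{2+|I|}\rho^3\varpi^{-j}m_{-3}$, then $|\nabla^j\partial^Ik|\lesssim\Lambda^{2+|I|}\rho^{2-j}$.*

Fix a smooth cut-off $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

**Proposition 4.5.** *For small $\varepsilon$ there is an admissible pair $(\zeta,h)$ with $\mathcal E(\zeta,h)\in\mathcal S(\rho^sm_{-3})$ for every $s$. On $W\times X$ it satisfies*
$$|\partial^I\zeta|\lesssim\Lambda^{|I|}\zeta,\qquad|\nabla^j\partial^Ih|\lesssim\Lambda^{2+|I|}\rho^{2-j}.\tag{4.3}$$

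*Proof.* Start with $(\zeta_0,P)$. The terms $\mathrm{Ric}(\bar g)$ and $L_{\zeta_0}P$ are bounded by $\Lambda^2\rho^4w^{-4}$, with corresponding bounds for derivatives. In $\Box P$ at least one derivative falls on $R_{\zeta_0}^{-1}$, because $p(u)$ and $p(v)$ each depend on a single null coordinate. It follows that $\mathcal N(\zeta_0,P)=\mathcal O(\rho^8m_{-7})=\mathcal O(\rho^5m_{-4})$. Thus $\mathcal E(\zeta_0,P)$ satisfies the additional hypothesis of Proposition 4.4. Since $\Box\zeta_0=0$, we also have $\Pi(\zeta_0,P)\in\mathcal S(\rho^3)$.

Let $s_n=3+n/2$. Suppose we have an admissible pair $(\zeta_n,h_n)$ whose errors satisfy
$$\mathcal E_n\in\mathcal S(\rho^{s_n}m_{-3}),\qquad\Pi_n\in\mathcal S(\rho^{s_n-1/2})\cap\mathcal S(\rho^3).$$
Define $\xi_n=\frac14\int_0^u\int_0^v\Pi_n$, so that $\Box\xi_n=-\Pi_n$. Derivatives commute with this integral, and $\rho$ is monotone in $u$ and $v$. Hence $\xi_n$ lies in the same spaces as $\Pi_n$.

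By (4.2), $\langle\mathcal E_n,o_{\zeta_0}\rangle_X-\pi^2\Pi_n=\mathcal O(\rho^{s_n})$. So Proposition 4.4 applies to $-\mathcal E_n$ and gives a tensor $k_n$. Put
$$(\zeta_{n+1},h_{n+1})=(\zeta_n,h_n)+\chi(\omega/\omega_n)\,(\xi_n,k_n),$$
where $\omega_n>0$ is a constant.

The $l$-th derivative of the cut-off is $O(\Lambda^l)$, uniformly in $\omega_n$, and $\rho\lesssim\omega_n^{1/4}$ on its support. We can therefore choose $\omega_n$ so small that two conditions hold. First, the first $n$ seminorms of the increment in $\mathcal S(\rho^{s_n-3/4})\times\mathcal S(\rho^{s_n-1/4}m_{-1})$ are at most $2^{-n}$. Second, its two components are bounded pointwise by $2^{-n}\zeta_0/100$ and $2^{-n}/100$.

The new pair is admissible. The errors caused by the cut-off are supported where $\rho\gtrsim\omega_n$, and there the classes do not depend on the power of $\rho$. Lemma 4.3 now gives the induction hypothesis for $n+1$.

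The pairs converge to an admissible $(\zeta,h)$ with $\zeta-\zeta_n\in\mathcal S(\rho^{s_n-1/2})$ and $h-h_n\in\mathcal S(\rho^{s_n}m_{-1})$. Lemma 4.3 gives $\mathcal E(\zeta,h)\in\mathcal S(\rho^{s_n}m_{-3})$ for every $n$. The bound (4.3) holds for $\zeta$ by admissibility, for $P$ by (4.1), and for $k_0$ by Proposition 4.4. It holds for the remaining part of $h$ because that part is $\mathcal O(\rho^{7/2}m_{-1})$. ∎

### 4.3 The existence theorem

Fix $(\zeta,h)$ from Proposition 4.5 and let $\mathscr L$ be the derivative of $\mathcal E(\zeta,\cdot)$ at $h$. From now on $\|\cdot\|$ is the $L^2$ norm on a slice $\{t\}\times\mathbb R\times X$.

The operator $\mathscr L$ has a time-dependent potential of size $\rho^{-2}$. The following estimate, proved in Section 5.2, shows that solutions nevertheless grow at most like a fixed power of $\omega$.

**Proposition 4.6.** *Let $\varepsilon$ be small. To each smooth invariant $\phi$, supported in $W\times X$ and with all derivatives square integrable on slices, one can assign an energy $\mathsf E(t)\gtrsim\|\phi\|^2$ that vanishes at $t=0$ and satisfies*
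$$\mathsf E'\lesssim\Lambda\mathsf E+\|\mathscr L\phi\|\,\mathsf E^{1/2}.$$

**Theorem 4.7.** *For small $\varepsilon$ and all $\sigma\in(0,1]$ there is a smooth invariant $\phi$ on $\{t\le2\}\times X$, supported in $W\times X$, such that $g=\eta+g_\zeta+h+\phi$ is Ricci-flat. For all $j$ and $N$,*
$$|\bar\nabla^j\phi|\lesssim\omega^N\qquad\text{and}\qquad|\bar\nabla^j\phi|\lesssim\varepsilon^N(1+r)^{-4}.$$

*Proof.* Solve $\mathcal E(\zeta,h+\phi)=0$ forwards in time, with $\phi=0$ for $t\le0$. The solution is invariant by uniqueness. Since $P\ge0$, the sets $\{u<0\}$ and $\{v<0\}$ are past sets for the exact waves. So $\phi$ is supported in $W\times X$. The gauge field $V$ vanishes for $t<0$, so $g$ is Ricci-flat for as long as it exists.

Let $f=\mathcal E(\zeta,h)$. By (4.1), $\|\bar\nabla^jf\|\lesssim\omega^N$ for all $j$ and $N$.

Assume for the moment that $|\phi|+|\bar\nabla\phi|\le\omega$. By (4.3), the tensors $\bar\nabla g$, $\bar\nabla e$ and $\bar\nabla dt$ are then $O(\Lambda)$. All derivatives of $h$ and $\overline{\mathrm{Rm}}$ are bounded by negative powers of $\omega$. Apply $\bar\nabla^j$ to (2.1) and use the ordinary energy identity for $g^{\alpha\beta}\bar\nabla_\alpha\bar\nabla_\beta$. This gives energies $\mathsf E_j\approx\|\bar\nabla^{j+1}\phi\|^2$ and constants $A_j$ with
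$$(\mathsf E_j^{1/2})'\lesssim\Lambda\mathsf E_j^{1/2}+\omega^{-A_j}\Big(\sum_{i\le j}\|\bar\nabla^i\phi\|+\|\mathcal P_j\|\Big)+\|\bar\nabla^jf\|.\tag{4.4}$$
Here $\mathcal P_j$ is a sum of products of at least two factors $|\bar\nabla^i\phi|$, each of order at most $j+1$, with total order at most $j+2$.

The slices have bounded geometry at scale $\omega$. So the Sobolev embedding $H^3\subset L^\infty$ holds with a constant bounded by a negative power of $\omega$. Choose $A\ge\max_{j\le6}A_j$ and put
$$\mathfrak E=\Big(\mathsf E+\sum_{j=0}^6\omega^{2A(j+1)}\mathsf E_j\Big)^{1/2}.$$

For $j\le6$, all factors in $\mathcal P_j$ except at most one have order at most four. Hence $\|\mathcal P_j\|\lesssim\omega^{-B}\mathfrak E^2$ for some $B$, as long as $\mathfrak E\leq\omega^B$. The same bound holds for $\|\mathscr L\phi+f\|$. The weights absorb the linear lower-order terms in (4.4), and their derivatives only contribute $O(\Lambda)\mathfrak E$. With Proposition 4.6, and after enlarging $B$, we obtain for every $N$
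$$\mathfrak E'\le C\Lambda\mathfrak E+C\omega^{-B}\mathfrak E^2+C_N\omega^N,$$
where $C$ does not depend on $N$.

Take $B$ so large that $\mathfrak E\le\omega^B$ also implies our assumption on $\phi$. As long as $\mathfrak E\le\omega^B$, we have $\mathfrak E'\le C'\Lambda\mathfrak E+C_N\omega^N$. Since $\omega'=\Lambda\omega$, for $N\ge C'$ this gives
$$\mathfrak E(t)\le C_N\int_0^t\Big(\frac{\omega(t)}{\omega(t')}\Big)^{C'}\omega(t')^N\,dt'\le2C_N\,\omega(t)^N.$$
Choose $N\geq B+1$. As $\omega\le\varepsilon$, this improves the bootstrap assumption when $\varepsilon$ is small. The solution therefore exists up to $t=2$, and $\mathfrak E\lesssim\omega^N$ for all $N$.

For $j\ge7$, all factors in $\mathcal P_j$ except at most one have order at most $j-3$. By induction on $j$, (4.4) becomes $(\mathsf E_j^{1/2})'\le C_j\Lambda\mathsf E_j^{1/2}+C_{j,N}\omega^N$. The same integration and the Sobolev embedding give the first pointwise bound.

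On $\{r\ge1\}$, $\phi$ solves a linear wave system whose coefficients are bounded together with all their derivatives, and whose source is $O(\varepsilon^Nr^{-4})$ with all derivatives. Energy estimates on backward cones give the second bound. ∎

### 4.4 The instability theorem

**Theorem 4.8.** *The theorem stated in the introduction holds. More precisely, for every $\theta>0$ the data can be chosen of size $O(\varepsilon^{1/2-\theta})$ in each $H^m$, and the singularity then forms after a time comparable to $\varepsilon^{-1}$.*

*Proof.* **Step 1: the limit $\sigma\to0$.** Let
$$\mathcal U=(\{t\le2\}\times X)\setminus(\{u\le0,\,v\le0\}\times S).$$
On compact subsets of $\mathcal U$, $w$ is bounded below uniformly in $\sigma$. By the Arzelà–Ascoli theorem, the metrics of Theorem 4.7 converge along a subsequence to a smooth vacuum metric $g$ on $\mathcal U$. All our estimates hold for $g$ with $\sigma=0$. Outside $W$ we have $g=\eta+g_{\zeta_0}+P$, and on $\{u\le0,v\le0\}$ this is flat.

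By (4.3), $\mathrm{Rm}(g)=\mathrm{Rm}(g_\zeta)+O(\Lambda/\rho)$ on $W$. On $S$, $|\mathrm{Rm}(g_\zeta)|$ is a positive constant times $\zeta^{-1}$. So at the points $(t,0,y)$ with $y\in S$ and $0<t\le1$,
$$R_{\alpha\beta\mu\nu}R^{\alpha\beta\mu\nu}\approx\zeta_0(t,0)^{-2}\approx\varepsilon^{-4}e^{2/t}.\tag{4.5}$$
For fixed $y$ these points form a timelike curve whose proper time is comparable to $t$.

**Step 2: the initial data.** At $t=1$ we have $\zeta_0\equiv\varepsilon^2$. The tensor $P$ decays only like $r^{-2}$, but its leading part is pure gauge. Put $q(u)=\int_0^up$ and $\varrho=((1+x^2)^2+r^4)^{-1/2}$, and define
$$\Phi(u,v,y)=\big(u+q(v)\varrho,\ v+q(u)\varrho,\ y\big).$$
Since $q$ and its derivatives are $O(\varepsilon^4)$, $\Sigma=\Phi(\{t=1\})$ is a spacelike graph with small gradient. We have
$$\Phi^*\eta=\eta-\varrho\,\big(p(u)du^2+p(v)dv^2\big)-\big(q(u)du+q(v)dv\big)d\varrho-d(q(u)\varrho)\,d(q(v)\varrho).$$
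The second term cancels the leading part of $P$, because $R_{\zeta_0}^{-1}-\varrho=O(w^{-2}(1+r)^{-4})$ for bounded $x$.

Let $G=\Phi^*g-\eta-g_{\varepsilon^2}$. At $t=1$ we claim that
$$\varepsilon^{j+|I|}|\nabla^j\partial^IG|\lesssim\varepsilon^{-\theta}\,1_{\{|x|\le2\}}\Big(\varepsilon^5w^{-4}+\varepsilon^3w^{-1}(1+r)^{-3}\Big)+\varepsilon^4(1+|x|+r)^{-3}.$$
The first term bounds $g_\zeta-g_{\zeta_0}$, since $\zeta-\zeta_0=\mathcal O(\rho^3)$. It also bounds $g_{\zeta_0}-g_{\varepsilon^2}$, which contributes only when $|I|\ge1$. The second term bounds $h-P$, $\phi$, the remainder of $P$, and the change of $g-\eta$ under $\Phi$. The third bounds the last two terms of $\Phi^*\eta$.

The right-hand side has $L^2$ norm $O(\varepsilon^{3-\theta})$ and supremum $O(\varepsilon^{1-\theta})$. Now multiply the metric by $\varepsilon^{-2}$ and dilate the coordinates accordingly. Then $g_{\varepsilon^2}$ becomes $g_1$, each derivative gains a factor $\varepsilon$, and $L^2$ norms gain a factor $\varepsilon^{-5/2}$. So the induced data are complete and satisfy
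$$\|\gamma-\gamma_0\|_{H^m}+\|K\|_{H^m}\lesssim\varepsilon^{1/2-\theta}.$$

**Step 3: the development.** We return to the unscaled metric, with $t$ increasing to the future. Let $\mathsf C=\{t\le-\sqrt{x^2+r^2}\}$, and let $M$ be the region on and below $\Sigma$ with $\mathsf C$ removed. The metric $g$ is uniformly close to $\eta+g_\zeta$. Hence $t$ is a time function, $\partial_t$ is timelike, and causal curves have bounded speed.

Consider a future-directed causal curve starting in $M$. While it is in the flat wedge $\{u\le0,v\le0\}$, the function $t+\sqrt{x^2+r^2}$ is positive and non-decreasing along it. For $t\le0$, the functions $u$ and $v$ are non-decreasing along it, because $P\ge0$. So the curve stays away from $\mathsf C$ and extends up to $\Sigma$. Thus $M$ is a past development of $\Sigma$.

Suppose $M$ were properly contained in the maximal past development $M'$. Then some past-directed timelike curve $c$ in $M$ converges to a point $\mathsf q\in M'\setminus M$. The set $J^+(\mathsf q)\cap J^-(\Sigma)$ is compact in $M'$.

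The function $t$ is bounded below on $c$. Otherwise, integral curves of $\partial_t\pm\frac12\partial_x$ starting on $c$ would reach an unbounded subset of $\Sigma$. Since $c$ has bounded speed and no endpoint in $M$, the coordinates $(t,x,r)$ converge along $c$ to a point $(t_*,x_*,r_*)$ of $\partial\mathsf C$.

The future of $c$ contains points with $|t|+|x|+r$ arbitrarily small. There are three cases:

- If $r_*>0$, follow the straight ingoing null rays in the flat wedge.
- If $r_*=0$ and $x_*>0$, follow $\partial_u$, which is null on $\{u\le0\}$, until $u=0$. For $x_*<0$ use $\partial_v$.
- If $r_*=x_*=0$, there is nothing to show.

The $g_\zeta$-distance from a point to $S$ is at most $r$. Hence $J^+(\mathsf q)$ meets $\{(t,0)\}\times S$ for every $t\in(0,1)$. By (4.5), a curvature invariant is then unbounded on a compact subset of $M'$. This is impossible, so $M=M'$.

**Step 4: conclusion.** Reverse the time orientation and put $T=-t$. Then $M$ is the maximal future development of $\Sigma$, and (4.5) gives property (1). After the rescaling in Step 2, the singularity occurs at time about $\varepsilon^{-1}$.

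The part of $M$ in the open flat wedge is $\mathcal F$, which is invariant under rescaling. The flat metric extends across the cone $T=\sqrt{x^2+r^2}$, $r>0$.

Consider the outgoing cone $T=\sqrt{x^2+r^2}-1$ in $\mathcal F$. At $x=0$ its generator is $\partial_T+\partial_r$, and the ingoing null normal $\partial_T-\partial_r$ has inner product $-2$ with it. The corresponding ingoing geodesics leave $M$ after affine length $1/2$, however large $r$ is at the start. This proves (2).

Finally, the chronological future of a point on the curve in (4.5) contains a point with $x=0$, $T<0$ and $r=r_1>0$. From there follow $\partial_T$ to $T=0$, and then the complete null ray $x=0$, $r=r_1+T$, which lies in $\mathcal F$ for $T>0$. This proves (3). ∎

## 5 Proofs of the Linear Estimates

### 5.1 The approximate inverse

*Proof of Proposition 4.4.* Write $L=L_{\zeta_0}$, $o=o_{\zeta_0}$ and $\chi=\chi(r)$. We first invert $L$ on each fibre, and then solve a flat wave equation for what is left.

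**Step 1: the fibre.** Let $c=\pi^{-2}\langle\chi f,o\rangle_X$. Since $\langle(1-\chi)f,o\rangle_X=\mathcal O(\rho^{s+2})$, we have $c\in\mathcal S(\rho^{s-1/2})$. Hence $co\in\mathcal S(\rho^{s+1/2}m_{-3})$.

The tensor $\chi f-co$ is orthogonal to $o$. By Proposition 3.1(3) we can solve $Lk_1=\chi f-co$ on each fibre, with
$$|\nabla^j\partial^Ik_1|\lesssim\rho^{s-\theta}w^{-1-j}.$$
To obtain the base derivatives, pull back by $y\mapsto\rho y$, which turns $L$ into $\rho^{-2}L_1$. A derivative at fixed $y$ differs from one at fixed $y/\rho$ by $\partial_a\log\rho=O(\Lambda)$ times the Lie derivative along $r\partial_r$. That Lie derivative preserves bounds of this form.

Under the additional hypothesis we have $|\partial^Ic|\lesssim\Lambda^{2+|I|}\rho^2$, and the same argument gives
$$|\nabla^j\partial^Ik_1|\lesssim\Lambda^{2+|I|}\rho^3w^{-1-j}.\tag{5.1}$$
In either case $k_1$ vanishes outside $W\times X$, and
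$$f_2:=f-\chi co-(\Box+L)(\chi k_1)=(1-\chi^2)f-[L,\chi]k_1-\Box(\chi k_1)\in\mathcal S(\rho^sm_{-1}).$$

**Step 2: flat space.** Let $\tilde\chi=1-\chi(r/\rho)$ and $f_3=\tilde\chi f_2$. Then $f_2-f_3\in\mathcal S(\rho^{s+2}m_{-3})$. Lift $f_3$ to $\mathbb R^{1,1}\times\mathbb R^4$ and let $k_2$ be the retarded solution of
$$(\Box+\Delta_0)k_2=f_3,$$
where $\Delta_0$ is the flat Laplacian. The tensor $k_2$ is invariant and supported in $W\times\mathbb R^4$.

Fix $(u_0,v_0)\in W$ and $y_0\in\mathbb R^4$, and let $\mu=\rho(u_0,v_0)^{s-\theta}(1+|y_0|)^{-4}$. Consider the past set
$$\{u\le u_0,\ v\le v_0,\ |y-y_0|\le5-t\}.$$
On it, monotonicity of $\rho$ gives $|\partial^If_3|\lesssim\mu/\min(r,1)$. The energy inequality therefore bounds the $L^2$ norm of every $\partial^Ik_2$ on this set by a multiple of $\mu$. Since
$$\partial^Ik_2(u_0,v_0,y)=\int_0^{u_0}\!\!\int_0^{v_0}\partial_u\partial_v\partial^Ik_2\,dv\,du,$$
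we get $\|\partial^Ik_2(u_0,v_0,\cdot)\|_{L^2(B_3(y_0))}\lesssim\mu$ for all $I$.

Now use the equation $\Delta_0\partial^Ik_2=\partial^If_3-\Box\partial^Ik_2$ on this fibre. Interior estimates bound each $\partial^Ik_2$ in $H^2\subset L^3$. Since $r^{-1}\in L^3_{\rm loc}(\mathbb R^4)$, they then bound it in $W^{2,3}\subset L^\infty$. Rescaled interior estimates on balls of radius $\frac12\min(r,1)$, and induction on $j$, give
$$|\nabla_0^j\partial^Ik_2|\lesssim\rho^{s-\theta}\min(r,1)^{-j}(1+r)^{-4}.$$
Thus $\tilde\chi k_2\in\mathcal S(\rho^sm_0)$.

**Step 3: the error.** Put $k=\chi k_1+\tilde\chi k_2$. On $\{r\ge\rho\}$ we have $g_{\zeta_0}-g_0=\mathcal O(\rho^4m_{-4})$, and the derivatives of $\tilde\chi$ are supported where $r\approx\rho$. Therefore
$$(\Box+L)(\tilde\chi k_2)-f_3=\mathcal O(\rho^{s+4}m_{-6})=\mathcal O(\rho^{s+1}m_{-3}).$$
Together with the bounds on $co$ and $f_2-f_3$, this proves the first claim. The second follows from (5.1) and $\tilde\chi k_2=\mathcal O(\rho^3m_0)$. ∎

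### 5.2 The energy estimate

*Proof of Proposition 4.6.* Write $(\cdot,\cdot)$ for the $L^2$ product on a slice. Let $\nu=o_\zeta/\pi$ and split
$$\phi=\kappa\nu+\psi,\qquad\kappa(t,x)=\langle\phi,\nu\rangle_X.$$
The energy will be equivalent to
$$\mathsf N^2=\|D_t\phi\|^2+\|D_x\phi\|^2+\|\nabla\psi\|^2+\Lambda^2\|\phi\|^2 .$$
This contains no fibre derivative of the harmonic part.

On each fibre, the $L^2$ norms of $D^I\nu$ and $\rho\nabla D^I\nu$ are $O(\Lambda^{|I|})$, where $D^I$ denotes base derivatives. Let $\delta_\varepsilon=\sup_W\Lambda\rho$, which tends to zero with $\varepsilon$. Using the Hardy inequality we get
$$\|\partial_a\kappa\|+\|D_a\psi\|+\|\psi/w\|\lesssim\mathsf N,\qquad\Lambda\|\rho D\phi\|\lesssim\delta_\varepsilon\mathsf N+\Lambda\|\phi\|\lesssim\mathsf N.\tag{5.2}$$
We also have
$$|[D_t,\nabla]T|\lesssim\Lambda\big(|\nabla T|+|T|/w\big),\qquad|[D_t,D_x]T|\lesssim\Lambda^2|T|.\tag{5.3}$$

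**Step 1: the operator.** Let $\mathsf h=(\bar g+h)^{-1}-\bar g^{-1}$ and $\mathsf G=\eta^{-1}+\mathsf h$. By (4.3),
$$|\mathsf h|\lesssim\Lambda^2\rho^2,\qquad|D_t\mathsf h|\lesssim\Lambda^3\rho^2,\qquad|D\mathsf h|+|\bar\nabla h|\lesssim\Lambda^2\rho,\qquad|\bar\nabla^2h|+|\overline{\mathrm{Rm}}||h|\lesssim\Lambda^2 .$$
Differentiating (2.1) and using Lemma 2.2, we find
$$\mathscr L\phi=D_\alpha(\mathsf G^{\alpha\beta}D_\beta\phi)+L_\zeta\phi+\mathcal B\phi+\mathcal R\phi,\qquad|\mathcal R\phi|\lesssim\Lambda^2|\phi|+\Lambda^2\rho|D\phi|.$$
By (5.2), $\|\mathcal R\phi\|\lesssim\Lambda\mathsf N$.

We pair this equation with
$$Z=(\partial_t\kappa)\nu+D_t\psi=D_t\phi-Y,\qquad Y=\kappa D_t\nu.$$
These tensors satisfy
$$\|Z\|\lesssim\mathsf N,\qquad\|Y\|\lesssim\Lambda\|\phi\|,\qquad\|D_aY\|\lesssim\Lambda\mathsf N,\qquad\|\rho DY\|\lesssim\mathsf N.$$

**Step 2: the divergence term.** Put
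$$\mathsf E^{(1)}=-(\mathsf G^{t\beta}D_\beta\phi,Z)+\tfrac12(\mathsf G^{\alpha\beta}D_\alpha\phi,D_\beta\phi).$$
Integration by parts shows that $-(D_\alpha(\mathsf G^{\alpha\beta}D_\beta\phi),Z)$ equals
$$\frac{d}{dt}\mathsf E^{(1)}-\tfrac12\big((D_t\mathsf h^{\alpha\beta})D_\alpha\phi,D_\beta\phi\big)+\big(\mathsf G^{\alpha\beta}D_\beta\phi,\ [D_\alpha,D_t]\phi-D_\alpha Y\big).$$
In the last two terms, the contribution of $\eta^{-1}$ involves only base derivatives, and it is $O(\Lambda\mathsf N^2)$. By (5.2) and (5.3), the contribution of $\mathsf h$ is at most a multiple of
$$\Lambda^3\|\rho D\phi\|\big(\|\rho D\phi\|+\|\phi\|\big)+\Lambda^2\|\rho D\phi\|\,\|\rho DY\|\lesssim\Lambda\mathsf N^2 .$$
The same bounds give
$$\mathsf E^{(1)}=\tfrac12\|D_t\phi\|^2+\tfrac12\|D_x\phi\|^2+O\big(\delta_\varepsilon\mathsf N^2+\Lambda\|\phi\|\mathsf N\big).$$

**Step 3: the fibre operator.** Because $L_\zeta\nu=0$, we have $(L_\zeta\phi,Z)=(L_\zeta\psi,D_t\psi)$. This is the reason for using $Z$ instead of $D_t\phi$. By (5.3), the bound $|D_t\mathrm{Rm}(g_\zeta)|\lesssim\Lambda w^{-2}$ and the Hardy inequality,
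$$-(L_\zeta\phi,Z)=\frac{d}{dt}\mathsf E^{(2)}+O(\Lambda\mathsf N^2),\qquad\mathsf E^{(2)}=\frac12\int Q_\zeta(\psi)\,dx .$$
Proposition 3.1(2) gives $\mathsf E^{(2)}\approx\|\nabla\psi\|^2$.

**Step 4: the cross term.** The operator $\mathcal B$ contains no base derivatives, so $\mathcal B\phi=\kappa\mathcal B\nu+\mathcal B\psi$. We have $\|\mathcal B\psi\|\lesssim\Lambda\mathsf N$.

The term $\kappa\mathcal B\nu$ is too large to be estimated directly. However, $\mathcal B\nu$ has exactly one base index by Lemma 2.2, so it is pointwise orthogonal to $\nu$. Hence
$$-(\kappa\mathcal B\nu,Z)=-(\kappa\mathcal B\nu,D_t\psi)=\frac{d}{dt}\mathsf E^{(3)}+\big(D_t(\kappa\mathcal B\nu),\psi\big),\qquad\mathsf E^{(3)}=-(\kappa\mathcal B\nu,\psi).$$
On each fibre, $\|w\mathcal B\nu\|_{L^2}\lesssim\Lambda$ and $\|wD_t(\mathcal B\nu)\|_{L^2}\lesssim\Lambda^2$. By (5.2), the last inner product is $O(\Lambda\mathsf N^2)$, and $|\mathsf E^{(3)}|\lesssim\Lambda\|\phi\|\mathsf N$.

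**Step 5: conclusion.** Define
$$\mathsf E=\mathsf E^{(1)}+\mathsf E^{(2)}+\mathsf E^{(3)}+C_1\Lambda^2\|\phi\|^2 .$$
For $C_1$ large and $\varepsilon$ small we have $\mathsf E\approx\mathsf N^2\gtrsim\|\phi\|^2$. Since $\Lambda$ is decreasing, $(\Lambda^2\|\phi\|^2)'\le2\Lambda^2\|\phi\|\|D_t\phi\|\lesssim\Lambda\mathsf N^2$. Adding the results of Steps 1 to 4 gives
$$\mathsf E'\le-(\mathscr L\phi,Z)+C\Lambda\mathsf N^2,$$
which proves the proposition. ∎
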